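\documentclass[12pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{enumerate}

\newcommand{\SU}{\mathrm{SU}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mft}{\mathfrak{t}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{GKM manifolds are not rigid up to finite ambiguity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We construct infinitely many $8$-dimensional Hamiltonian GKM $T^3$-manifolds with connected stabilizers which have the same GKM graph and the same x-ray, but pairwise distinct real homotopy types. Both the dimension and the complexity are the smallest possible. More generally, such families exist, with possibly disconnected stabilizers, in every dimension $2n\geq 8$ and for every torus of rank $2\leq r<n$. These are exactly the cases in which the graph was not known to determine the rational homotopy type. The examples are not formal. In particular, a closed symplectic manifold with a Hamiltonian torus action with isolated fixed points need not have the homotopy type of a compact K\"ahler manifold.
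\end{abstract}

\section{Introduction}

Delzant's theorem \cite{Delzant}, which recovers a symplectic toric manifold from its momentum polytope, is the model for many attempts to describe torus actions combinatorially. For the actions studied by Goresky, Kottwitz and MacPherson \cite{GKM}, the polytope is replaced by a labelled graph. This GKM graph determines the rational cohomology ring. If the stabilizers are connected, it also determines the integral cohomology ring and the characteristic classes, and for simply-connected $6$-manifolds this is enough to recover the diffeomorphism type \cite{GKZ6}.

Goertsches, Konstantis and Zoller \cite{GKZ} showed that rigidity ends in dimension $8$. They found GKM $T^3$-actions with connected stabilizers and equal graphs on the two $S^2$-bundles over $S^6$, as well as a Hamiltonian pair of $\CC P^1$-bundles over $\CC P^3$. The members of each pair are told apart by the torsion in one homotopy group; they are formal and rationally equivalent. The recent counterexamples to cohomological rigidity for projective toric manifolds \cite{FGIL} are formal as well. Formal examples cannot lead to infinite families, since only finitely many homotopy types of simply-connected formal finite complexes share a given integral cohomology ring \cite{KT}. This leaves open whether the GKM graph determines the rational homotopy type, and whether it determines the manifold up to finitely many possibilities.

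We answer both questions in the negative, in the dimension and complexity of \cite{GKZ}, and even for Hamiltonian actions.

\begin{thm}\label{thm:main}
There are infinitely many simply-connected $8$-dimensional Hamiltonian GKM $T^3$-manifolds with connected stabilizers which have the same signed GKM graph, x-ray and Duistermaat--Heckman measure, and whose real homotopy types are pairwise distinct. None of them is formal.
\end{thm}

The common graph is that of a smooth projective toric variety $Y$ with the action of a subtorus. Every member of the family has the integral cohomology ring, the Chern classes and the symplectic class of $Y$. In particular it has the hard Lefschetz property.

Theorem \ref{thm:main} allows us to settle the question for every dimension and every rank.

\begin{thm}\label{thm:range}
Let $2\leq r\leq n$.
\begin{enumerate}[(a)]
\item If $n\leq 3$ or $r=n$, then the GKM graph of a simply-connected $2n$-dimensional GKM $T^r$-manifold determines its rational homotopy type.
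\item In all other cases there are infinitely many simply-connected, non-formal, $2n$-dimensional Hamiltonian GKM $T^r$-manifolds with the same signed GKM graph and x-ray whose real homotopy types are pairwise distinct. For $r=n-1$ they can be chosen with connected stabilizers.
\end{enumerate}
\end{thm}

Part (a) follows from known results and is included to show that (b) is sharp.

Tolman \cite{Tolman} and Woodward \cite{Woodward} constructed Hamiltonian torus actions with isolated fixed points that admit no invariant K\"ahler structure. Their manifolds do carry non-invariant K\"ahler structures \cite{GKZ6}. Finding a Hamiltonian torus action with isolated fixed points on a manifold with no K\"ahler structure at all is recorded as a long-standing open problem in \cite[Section 1]{KSZ}. Compact K\"ahler manifolds are formal \cite{DGMS}, so restricting our actions to a generic circle gives the following

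\begin{cor}\label{cor:kahler}
In every dimension $2n\geq 8$ there are infinitely many homotopy types of closed symplectic manifolds which admit a Hamiltonian circle action with isolated fixed points and are not homotopy equivalent to any compact K\"ahler manifold.
\end{cor}

In the $S^2$-bundles over $S^6$ from \cite{GKZ}, any three weights at a fixed point are linearly independent. This is not so for the manifolds in Theorem \ref{thm:main}, but it can be achieved in the smooth category.

\begin{thm}\label{thm:gkm3}
There are infinitely many simply-connected $8$-dimensional GKM $T^3$-manifolds with connected stabilizers, the same GKM graph and pairwise distinct real homotopy types, such that any three weights at a fixed point are linearly independent.
\end{thm}

To obtain the examples we cut $Y$ along a level set of one component of the momentum map and reglue it by an equivariant symplectomorphism which is trivial near the one-skeleton. This map resembles the Dehn twists along $S^3\times D^3$ that occur in mapping class groups of $6$-manifolds, cf.\ \cite{KreckSu}. The idea of moving the non-generic orbits inside the reduced spaces while keeping all local data fixed goes back to the paintings of Karshon and Tolman \cite{KarshonTolman}. We detect the effect with the pentagonal Massey tensor of Nagy and Nordstr\"om \cite{NN}. Non-formal simply-connected symplectic manifolds as such are due to Babenko and Taimanov \cite{BT} and, in dimension $8$, to Fern\'andez and Mu\~noz \cite{FM}.

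Our $8$-dimensional examples have $36$ fixed points, and we make no claim that this number is minimal. We also do not know whether the actions in Theorem \ref{thm:gkm3} can be chosen Hamiltonian.

\section{GKM manifolds and Massey products}\label{sec:GKM}

Cohomology has real coefficients unless stated otherwise. An effective action of a torus $T$ on a closed connected orientable manifold $M$ is \emph{GKM} if $H^{\mathrm{odd}}(M;\ZZ)=0$, the fixed point set is finite, and the \emph{one-skeleton} $M_1$, which is the union of the orbits of dimension at most one, consists of finitely many invariant $2$-spheres. The \emph{GKM graph} is $M_1/T$, with each edge labelled by the weight of its sphere. An invariant symplectic form fixes the signs of the weights and gives the \emph{signed} GKM graph. The \emph{x-ray} of a Hamiltonian action is the poset of components of the fixed point sets of all subgroups, together with their momentum images.

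By \cite{GKM}, the restriction $H_T^*(M)\to H_T^*(M^T)$ is injective, its image depends only on $M_1$, and $H^*(M)$ is the quotient of $H_T^*(M)$ by the ideal generated by $H^{>0}(BT)$. An equivariant identification of the one-skeleta of two GKM manifolds therefore induces an isomorphism of their cohomology rings. For connected stabilizers it is defined over $\ZZ$, and it preserves Chern classes if the signed graphs agree \cite[Section 3]{GKZ6}. Two classes of degree $2$ correspond if and only if they have the same restriction to the one-skeleton. Indeed, if a class vanishes on all invariant spheres, then an equivariant lift of it is constant on the connected graph, so the class is zero.

Two manifolds have the same \emph{real homotopy type} if their de Rham algebras are connected by quasi-isomorphisms of commutative differential graded algebras. This holds whenever they are homotopy equivalent, or simply-connected and rationally equivalent. The invariant we use is a special case of the tensor in \cite[Section 2]{NN}.

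\begin{defn}
Let $\mathcal A$ be a commutative differential graded algebra with $H^3(\mathcal A)=0$. A \emph{pentagon} is a family of classes $a_j\in H^2(\mathcal A)$, $j\in\ZZ/5$, with $a_ja_{j+1}=0$ for all $j$. Choose representatives $\alpha_j$ of $a_j$ and elements $\gamma_j$ with $d\gamma_j=\alpha_j\alpha_{j+1}$, and put
\[
\Theta=\sum_j\alpha_j\gamma_{j+1}\gamma_{j+3},\qquad \PP(a_1,\ldots,a_5)=[\Theta]\in H^8(\mathcal A).
\]
\end{defn}

\begin{lem}[Nagy--Nordstr\"om]\label{lem:pentagon}
The class $\PP(a_1,\ldots,a_5)$ is well defined and natural. It is preserved by equivalences of real homotopy types and vanishes on formal manifolds.
\end{lem}

\begin{proof}
The terms of $\Theta$ containing $\gamma_j$ add up to $\gamma_j\nu_j$, where
\begin{equation}\label{eq:nu}
\nu_j=\alpha_{j+4}\gamma_{j+2}-\alpha_{j+2}\gamma_{j+3}.
\end{equation}
Each $\nu_j$ is closed, hence so is $\Theta$. As $H^3(\mathcal A)=0$, any two sets of choices are related by finitely many moves of two kinds: adding $d\lambda$ to $\gamma_j$, or adding $d\lambda$, $\lambda\alpha_{j+1}$, $\alpha_{j-1}\lambda$ to $\alpha_j$, $\gamma_j$, $\gamma_{j-1}$. Perform such a move with $t\lambda$ in $\mathcal A\otimes\Lambda(t,dt)$. The resulting $\Theta$ is closed, so its values at $t=0$ and $t=1$ are cohomologous. Naturality is now clear, and if the differential vanishes we can take all $\gamma_j=0$.
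\end{proof}

\section{The minimal example}\label{sec:example}

We construct Hamiltonian $T^3$-manifolds $M_k$, indexed by $k=(k_1,k_2)\in\ZZ^2$, such that $M_0$ is toric. One parameter would suffice for non-formality. The second is needed to obtain infinitely many real homotopy types.

\subsection{The toric model}\label{sec:toric}

On $\RR^4$ with coordinates $(x,y,s,h)$ consider the functions
\[
\rho_0=y-h,\qquad \rho_1=x+h,\qquad \rho_2=100-x-y+h,\qquad \sigma_\pm=100\mp s+h.
\]
Let $\Delta$ be the polytope defined by
\begin{gather}
\rho_0,\rho_1,\rho_2\geq 0,\qquad \rho_i+\rho_0\geq 4,\qquad \rho_i+2\rho_0\geq 6\qquad (i=1,2),\label{eq:B}\\
\sigma_\pm\geq 0,\qquad \sigma_\pm+\rho_0\geq 1,\label{eq:D}\\
-10\leq h\leq 10.\label{eq:h}
\end{gather}

For fixed $h$, the inequalities \eqref{eq:B} describe a triangle in which each of the two corners on the side $\rho_0=0$ has been cut off twice. The corresponding toric surface $B$ is a fourfold blow-up of $\CC P^2$. The space $W=H^2(B)$ has a basis $H,e_1,\ldots,e_4$, orthogonal for the intersection form, with $\langle H,H\rangle=1$ and $\langle e_j,e_j\rangle=-1$. The edge $\rho_0=0$ corresponds to a curve $C$ of class
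\[
c=H-e_1-e_2-e_3-e_4,\qquad \langle c,c\rangle=-3.
\]
The edges $\rho_i=0$, $\rho_i+\rho_0=4$ and $\rho_i+2\rho_0=6$ have the classes
\[
H-e_{2i-1},\qquad u_i:=e_{2i-1}-e_{2i},\qquad e_{2i}.
\]

Adding \eqref{eq:D} gives a Delzant polytope of the blow-up $D$ of $B\times\CC P^1$ along $C\times\{0\}$ and $C\times\{\infty\}$. Its normal fan is the same for all $h\in[-10,10]$. Hence $\Delta$ is a Delzant polytope, and its toric manifold $Y$ is a $\CC P^1$-bundle over $D$. We identify $D$ with the section $h=10$. We use the model $Y=(\Delta\times T^4)/{\sim}$, in which the symplectic structure over an open subset of $\Delta$ depends only on that subset, and we normalize the rotation of $\CC$ to have momentum map $|z|^2$.

Let $f$ be the class in $H^2(D)$ coming from a point of $\CC P^1$, let $E_\pm$ be the classes of the exceptional divisors $\sigma_\pm+\rho_0=1$, and let $p\in H^4(D)$ be the class coming from a point of $B$. With $l_\pm$ the classes of the exceptional fibers, we have
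\[
V:=H^2(D)=W\oplus\RR f\oplus\RR E_-\oplus\RR E_+,\qquad H^4(D)=\RR p\oplus Wf\oplus\RR l_-\oplus\RR l_+.
\]
For $w,w'\in W$ the products are
\begin{equation}\label{eq:ring}
ww'=\langle w,w'\rangle p,\quad f^2=fE_\pm=E_-E_+=0,\quad wE_\pm=\langle w,c\rangle l_\pm,\quad E_\pm^2=cE_\pm-cf.
\end{equation}
Moreover $pE_\pm=0$ and $\int_Dpf=1$.

For a facet $F$ of $\Delta$, let $\varepsilon_F\in\{0,\pm1\}$ be the coefficient of $h$ in its defining inequality. If $t$ is the sum of the classes of the sections $h=\pm10$, then
\begin{equation}\label{eq:L}
H^*(Y)=H^*(D)[t]/(t^2-L^2),\qquad L=\sum_F\varepsilon_F[F]=H+2f.
\end{equation}
Here the sum runs over the facets in \eqref{eq:B} and \eqref{eq:D}. To evaluate it, note that in $D$ the facets $\rho_0=0$ and $\sigma_\pm=0$ have the classes $c-E_--E_+$ and $f-E_\pm$.

Let $T=T^3\subset T^4$ be the subtorus with momentum map $(x,y,s)$.

\begin{lem}\label{lem:YGKM}
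The $T$-action on $Y$ is GKM and has connected stabilizers.
\end{lem}

\begin{proof}
Consider a point over the relative interior of a face $F_1\cap\dots\cap F_m$. Its stabilizer in $T^4$ is a torus $(S^1)^m$. Its stabilizer in $T$ is the kernel of the character of this torus with exponents $\varepsilon_{F_1},\ldots,\varepsilon_{F_m}$. This kernel is connected, and it has dimension $m-1$ unless all exponents vanish.

The facets with $\varepsilon_F=0$ are $\rho_i+\rho_0=4$ and $\sigma_\pm+\rho_0=1$. They are pairwise disjoint: we have $\rho_0+\rho_1+\rho_2\geq 90$ and $\sigma_-+\sigma_+\geq 180$, while $\rho_0\geq 2$ on the first two and $\rho_0\leq 1$ on the last two. So $T$ and $T^4$ have the same fixed points and the same one-skeleton.
\end{proof}

\subsection{The construction}\label{sec:construction}

Let $Z$ be the toric $6$-manifold defined by \eqref{eq:B} and \eqref{eq:h} in the coordinates $(x,y,h)$. We identify $B$ with its submanifold $h=10$. For $|s|\leq 1$ the inequalities \eqref{eq:D} hold automatically, so
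\[
Y^0:=\{|s|<1\}=Z\times S^1\times(-1,1).
\]
Accordingly $T=T^2\times S^1$, where $T^2$ acts on $Z$ with momentum map $\mu=(x,y)$. As in Lemma \ref{lem:YGKM}, the $T^2$-fixed points of $Z$ lie over the vertices of its polytope.

For $i=1,2$ put $r_i=\rho_i+\rho_0$ and $N_i=\{7<r_i<9\}\subset Z$. These two open sets are disjoint and contain no fixed points. In the coordinates $(\rho_i,\rho_0,h)$ the only inequalities relevant to $N_i$ are $\rho_i,\rho_0\geq0$ and \eqref{eq:h}. Thus, symplectically,
\[
N_i=\{(z_i,z_0)\in\CC^2\mid 7<|z_i|^2+|z_0|^2<9\}\times S^2,
\]
where $|z_j|^2=\rho_j$ and $h$ is the height function on $S^2$.

Let $q\colon N_i\to S^3$ be the radial projection of the first factor, and let $\upsilon$ be the pullback of a volume form of total volume one. We have $H^2_c(N_i)=0$, and integration over a fiber of $q$ identifies $H^3_c(N_i)$ with $\RR$. For a compactly supported diffeomorphism $\Phi$ of $N_i$ we define
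\[
\var(\Phi)=[\Phi^*\upsilon-\upsilon]\in H^3_c(N_i)=\RR.
\]
This is the degree of $q\circ\Phi$ on a fiber of $q$. It is additive under composition, because compactly supported diffeomorphisms act trivially on $H^3_c(N_i)\cong H_3(N_i)$.

Our aim is a symplectomorphism with $\var\neq0$. We obtain it from the following version of minimal coupling.

\begin{lem}\label{lem:gauge}
Let $K$ be a compact Lie group, and let $K\times T^2$ act on a symplectic manifold with equivariant momentum map $(J,\mu)$. For a smooth map $g\colon(\mft^2)^*\to K$ put
\[
\zeta(z)=\big\langle J(z),(g^{-1}dg)_{\mu(z)}\big\rangle\in(\mft^2)^{**}=\mft^2,\qquad \Phi(z)=\exp(\zeta(z))\,g(\mu(z))\,z.
\]
Then $\Phi$ is a $T^2$-equivariant symplectomorphism which preserves $\mu$.
\end{lem}

\begin{proof}
The map $\zeta$ is $T^2$-invariant and $\mu$ is $K\times T^2$-invariant. So $\Phi$ is the composition of two equivariant diffeomorphisms that preserve $\mu$.

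For any Hamiltonian action with equivariant momentum map $m$ and any smooth map $a$ to the acting group, $z\mapsto a(z)z$ pulls $\omega$ back to $\omega\pm d\langle m,a^{-1}da\rangle$, with a sign depending only on conventions. For $a=(g\circ\mu,\exp\zeta)$ the form
\[
\langle m,a^{-1}da\rangle=\langle J,\mu^*(g^{-1}dg)\rangle+\langle\mu,d\zeta\rangle=\langle d\mu,\zeta\rangle+\langle\mu,d\zeta\rangle=d\langle\mu,\zeta\rangle
\]
is closed.
\end{proof}

\begin{prop}\label{prop:twist}
For $i=1,2$ there is a $T^2$-equivariant symplectomorphism $\Phi_i$ of $Z$ which preserves $\mu$, has compact support in $N_i$, and satisfies $\var(\Phi_i)=\pm1$.
\end{prop}

\begin{proof}
The involution $(x,y,h)\mapsto(100-x-y,y,h)$ exchanges the two cases, so we take $i=1$. On $N_1$ we have $x=|z_1|^2-h$ and $y=|z_0|^2+h$. Let $U\subset\RR^2$ be the open disc of radius $1/2$ about $\mu_0=(4,4)$. Then $\mu^{-1}(U)\subset N_1$, and $|h|<10$ on this set, so the longitude $\vartheta$ of $S^2$ is defined there. Put $w=(e^{i\vartheta}z_1,z_0)$. In these coordinates
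\[
\mu^{-1}(U)=\{(w,x,\vartheta)\in\CC^2\times\RR\times S^1\mid (x,|w|^2-x)\in U\},\qquad \omega=\omega_{\CC^2}-\tfrac1{2\pi}dx\wedge d\vartheta.
\]
Hence the standard action of $\SU(2)$ on $w$ is a Hamiltonian action on $\mu^{-1}(U)$ which commutes with $T^2$. Its diagonal circle has momentum map $|z_1|^2-|z_0|^2$, so the action of this circle extends to all of $N_1$.

Choose a smooth map $\varphi\colon\RR^2\setminus\{\mu_0\}\to\RR/2\pi\ZZ$ which is the polar angle near $\mu_0$ and vanishes outside the strip $|x+y-8|\leq 1/2$. Choose a function $\varrho$ of $|\mu-\mu_0|$ which increases smoothly from $0$ to $\pi/2$, equals $|\mu-\mu_0|$ near $\mu_0$, and equals $\pi/2$ for $|\mu-\mu_0|\geq 1/4$. Put
\[
a=e^{i\varphi}\sin\varrho,\qquad b=\cos\varrho,\qquad g=\begin{pmatrix}a&-b\\ b&\bar a\end{pmatrix}\colon\RR^2\to\SU(2).
\]
The map $g$ is smooth. It is diagonal for $|\mu-\mu_0|\geq1/4$ and trivial outside the strip. The function $a$ has a single zero, at $\mu_0$, and this zero is nondegenerate.

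Apply Lemma \ref{lem:gauge} with $K=\SU(2)$ over $U$, and with the diagonal circle over $|\mu-\mu_0|>1/4$. The two formulas agree on the overlap and give the identity outside the strip. Since $r_1=x+y$, they define a symplectomorphism $\Phi_1$ with compact support in $N_1$.

To compute $\var(\Phi_1)$ we count the points of the fiber $\Sigma=\{z_0=0,\ z_1>0\}$ which $q\circ\Phi_1$ sends to $(0,1)$. Outside $\mu^{-1}(U)$ the map $\Phi_1$ moves points within their orbits under the toric action, so it preserves $\{z_0=0\}$ and there are no such points. On $\Sigma\cap\mu^{-1}(U)$ we use the coordinates $(\mu,\vartheta)$. The $z_1$-coordinate of $\Phi_1$ is $a(\mu)$ times a nowhere vanishing function, so it vanishes exactly on the circle $\mu=\mu_0$, and it does so transversally. This circle is an orbit of the subgroup of $T^2$ generated by $y$, which rotates $z_0$ with weight one. By equivariance, the argument of the $z_0$-coordinate of $\Phi_1$ runs once around $S^1$, at constant speed, along this circle. So there is exactly one preimage, and it is regular.
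\end{proof}

For $k\in\ZZ^2$ let $\Phi=\Phi_1^{k_1}\Phi_2^{k_2}$, and extend it to $Y^0$ by the identity on $S^1\times(-1,1)$. Put $Y^-=\{s<1\}$ and $Y^+=\{s>-1\}$. We define
\[
M_k=Y^-\cup_\Phi Y^+
\]
by identifying $z\in Y^0\subset Y^-$ with $\Phi(z)\in Y^0\subset Y^+$. This is a closed symplectic manifold with a Hamiltonian $T$-action and momentum map $(x,y,s)$.

\begin{prop}\label{prop:samegraph}
The manifold $M_k$ is a simply-connected GKM manifold with connected stabilizers. It has the same one-skeleton, signed GKM graph, x-ray and Duistermaat--Heckman measure as $Y$.
\end{prop}

\begin{proof}
All stabilizers of $M_k$ occur in $Y$. The one-skeleton of $Y$ meets $Y^0$ in $Z^{T^2}\times S^1\times(-1,1)$, and $\Phi$ is the identity near this set. So a neighbourhood of the one-skeleton is unchanged.

As $\Phi$ is equivariant and fixes $Z^{T^2}$ pointwise, it acts trivially on $H^*_{T^2}(Z;\ZZ)$, and hence on $H^*(Z;\ZZ)$. Therefore the restriction map
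\[
H^*(Y^-;\ZZ)\oplus H^*(Y^+;\ZZ)\to H^*(Y^0;\ZZ)
\]
is the same in the Mayer--Vietoris sequences of $M_k$ and of $Y$. This gives $H^{\mathrm{odd}}(M_k;\ZZ)=0$. Similarly $\Phi$ acts trivially on $\pi_1(Y^0)=\pi_1(S^1)$, so $\pi_1(M_k)=\pi_1(Y)=1$ by van Kampen's theorem.

Every component of the fixed point set in $Z$ of a subgroup of $T^2$ contains a $T^2$-fixed point, so $\Phi$ maps it to itself. Thus the components of the fixed point sets of subgroups of $T$ are glued from the same pieces, in the same pattern, in $M_k$ and in $Y$. Since $\Phi$ preserves the momentum map and the symplectic form, the x-rays and the Duistermaat--Heckman measures agree.
\end{proof}

From now on we identify $H^*(M_k)$ with $H^*(Y)$ as in Section \ref{sec:GKM}. The symplectic classes correspond, because their equivariant extensions have the same values at the fixed points.

\subsection{Massey products}\label{sec:massey}

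Let $\Pi\subset W$ be the orthogonal complement of $H$ and $c$, that is,
\[
\Pi=\Big\{\sum v_je_j\ \Big|\ \sum v_j=0\Big\}.
\]
It is a negative definite space of dimension three which contains $u_1$ and $u_2$. For orthogonal $v,v'\in\Pi$ put
\begin{equation}\label{eq:pentagon}
(a_1,\ldots,a_5)=(v,\ v',\ 3H+c,\ E_--E_+,\ c-E_--E_+).
\end{equation}
This is a pentagon by \eqref{eq:ring}. Indeed $\langle 3H+c,c\rangle=0$, and
\[
a_4a_5=(cE_--E_-^2)-(cE_+-E_+^2)=cf-cf=0.
\]

\begin{prop}\label{prop:massey}
After replacing each $\Phi_i$ by its inverse if necessary, we have, for all $k$ and all orthogonal $v,v'\in\Pi$,
\[
\int_{M_k}\PP(a_1,\ldots,a_5)=\sum_{i=1}^2k_i\langle u_i,v\rangle\langle u_i,v'\rangle.
\]
\end{prop}

\begin{proof}
Every sign $\pm$ in front of an expression in this proof depends at most on $i$. We write $\Omega_i=N_i\times S^1\times(-1,1)\subset Y^0$, and we regard $B\times S^1$ as the hypersurface $s=0$ of $D$.

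\smallskip
\noindent\emph{Step 1: Forms on $Y$.} There is a smooth map $\beta\colon Y\to B$, homotopic to the composition $Y\to D\to B$, which is the projection on $B\times S^1$ and maps $\Omega_i$ into $S_i=\{6.5\leq r_i\leq 9.5\}\subset B$.

To see this, let $Q$ be the polygon of $B$. Consider continuous maps $\Delta\to Q$ which send each facet from \eqref{eq:B} into the corresponding edge, and the facets $\sigma_\pm+\rho_0=1$ into the edge $\rho_0=0$. Together with the projection $T^4\to T^2$, any such map induces a map $Y\to B$, and the toric morphism arises in this way. As the faces of $Q$ are convex, these maps are all homotopic and can be patched by partitions of unity. For $|s|\leq1$ we may therefore choose one which is the projection on $h=10$ and preserves $\rho_0$ and $\rho_i$ on $7\leq r_i\leq 9$. A smooth approximation relative to $B\times S^1$ gives $\beta$.

Put $(x_1,\ldots,x_5)=(v,v',3H+c,0,c)\in W^5$. As $S_i\cong S^3\times[0,1]$, we can represent $x_j$ by a closed form $\xi_j$ on $B$ which vanishes on $S_1\cup S_2$, with $\xi_4=0$. Represent $E_\pm$ by Thom forms $\eta_\pm$ on $Y$ supported in $\{\pm s>1\}$. Then the forms
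\[
\alpha_j=\beta^*\xi_j\quad(j=1,2,3),\qquad \alpha_4=\eta_--\eta_+,\qquad \alpha_5=\beta^*\xi_5-\eta_--\eta_+
\]
represent the $a_j$ and vanish on $\Omega_1\cup\Omega_2$. Choose $\gamma_j$ with $d\gamma_j=\alpha_j\alpha_{j+1}$. The pentagon is pulled back from the $6$-manifold $D$, so $\int_Y\Theta=0$.

Let $\chi$ be a smooth function which equals $1$ on $(-\infty,7.1]$ and $0$ on $[8.9,\infty)$, and put $\chi_i=\chi(r_i)$. The region $\{r_i\leq 8\}\subset B$ is a twice blown up ball, and its second homology is spanned by $e_{2i-1}$ and $e_{2i}$. Hence $\chi_i\xi_j$ is a closed form representing $\pi_ix_j$, where $\pi_i$ is the orthogonal projection of $W$ onto the span of $e_{2i-1}$ and $e_{2i}$. The form $\gamma_j$ is closed on $\Omega_i$. By Stokes' theorem, its integral over the sphere $\{r_i=8\}\subset B\times\{\mathrm{pt}\}$ is
\begin{equation}\label{eq:w}
m_{ij}=\langle\pi_ix_j,x_{j+1}\rangle.
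\end{equation}

\smallskip
\noindent\emph{Step 2: Forms on $M_k$.} The $\alpha_j$ vanish on the support of $\Phi$, so they define closed forms on $M_k$. Their restrictions to the one-skeleton are unchanged, so they still represent the $a_j$.

The $\gamma_j$ need a correction. Let $\tau$ be a Thom form of $B\subset Z$. Then $d(\chi_i\tau)$ has compact support in $N_i$ and integral $\pm1$ over a fiber of $q$. On $\Omega_i$, the form $\gamma_j$ is the sum of $\pm m_{ij}\upsilon$, a multiple of $\omega_{S^2}\wedge d\theta$ and an exact form, where $\theta$ is the coordinate on $S^1$. Since $H^2_c(N_i)=0$ and $\var(\Phi_i^{k_i})=\pm k_i$, it follows that on $Y^0$
\[
\Phi^*\gamma_j-\gamma_j=d\lambda_j,\qquad \lambda_j=\sum_i\pm k_im_{ij}\,\chi_i\tau+\lambda_j',
\]
where $\lambda_j'$ is supported in $\Omega_1\cup\Omega_2$.

Let $\psi$ be a function of $s$ which is $0$ near $-1$ and $1$ near $1$. Define $\gamma_j'$ on $M_k$ to be $\gamma_j$ outside $Y^0$, and $\gamma_j+d(\psi\lambda_j)$ on $Y^0\subset Y^-$. Near $s=1$ the latter form is $\Phi^*\gamma_j$. So $\gamma'_j$ is smooth, and $d\gamma'_j=\alpha_j\alpha_{j+1}$. Let $\Theta'$ be the resulting $8$-form on $M_k$.

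On $Y^0\setminus(\Omega_1\cup\Omega_2)$ we have $\gamma_j'-\gamma_j=\sum_i\pm k_im_{ij}\,d\psi\wedge\chi_i\tau$, and the product of any two such differences is zero. With $\nu_j$ as in \eqref{eq:nu} we get
\[
\Theta'-\Theta=\sum_i\pm k_i\sum_jm_{ij}\,d\psi\wedge\tau\wedge\chi_i\nu_j .
\]
This formula holds on all of $Y^0$, as both sides vanish on $\Omega_1\cup\Omega_2$. The form $\chi_i\nu_j$ is closed, and $d\psi\wedge\tau$ is Poincar\'e dual to $B\times S^1$ in $Y^0$. Therefore
\begin{equation}\label{eq:difference}
\int_{M_k}\Theta'=\sum_i\pm k_i\sum_jm_{ij}\int_{B\times S^1}\chi_i\nu_j.
\end{equation}

\smallskip
\noindent\emph{Step 3: Evaluation.} Orient $B\times S^1$ as the boundary of $D^-=D\cap\{s\leq0\}$. On $B\times S^1$ we have $\chi_i\alpha_j=\beta^*(\chi_i\xi_j)$, so
\[
\int_{B\times S^1}\chi_i\alpha_j\gamma_l=\int_{D^-}\beta^*(\chi_i\xi_j)\,\alpha_l\alpha_{l+1}.
\]
The form $\eta_+$ vanishes on $D^-$. Expand the integrand on the right in powers of $\eta_-$. The terms without $\eta_-$ are pullbacks of $6$-forms on $B$ and vanish. The terms linear in $\eta_-$ integrate to zero because $pE_-=0$. A quadratic term occurs only for $l=4$, and it contributes
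\[
-\int_D(\pi_ix_j)E_-^2=\langle\pi_ix_j,c\rangle.
\]
By \eqref{eq:nu} and \eqref{eq:w}, the inner sum in \eqref{eq:difference} is thus
\[
\langle\pi_ix_2,x_3\rangle\langle\pi_ix_1,c\rangle-\langle\pi_ix_1,x_2\rangle\langle\pi_ix_3,c\rangle.
\]
For $i=1$ we have $\pi_1x_3=\pi_1c=-e_1-e_2$, and this expression becomes
\[
(v_1'+v_2')(v_1+v_2)-2(v_1v_1'+v_2v_2')=-(v_1-v_2)(v_1'-v_2')=-\langle u_1,v\rangle\langle u_1,v'\rangle.
\]
The case $i=2$ is the same. Inverting $\Phi_i$ changes the sign of the $i$-th summand.
\end{proof}

Define a self-adjoint endomorphism $S_k$ of $\Pi$ by
\[
S_kv=k_1\langle u_1,v\rangle u_1+k_2\langle u_2,v\rangle u_2.
\]
Its eigenvalues are $0$, $-2k_1$ and $-2k_2$, and the number in Proposition \ref{prop:massey} is $\langle S_kv,v'\rangle$. We will repeatedly use that a bilinear form which vanishes on all orthogonal pairs of a nondegenerate inner product is a multiple of that inner product. Indeed, every vector is an eigenvector of the associated endomorphism. As $S_k$ is not scalar for $k\neq0$, Lemma \ref{lem:pentagon} gives the following

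\begin{cor}\label{cor:nonformal}
For $k\neq0$ and $j\geq0$ the manifold $M_k\times(\CC P^1)^j$ is not formal.
\end{cor}

\subsection{Real homotopy types}\label{sec:types}

A homotopy equivalence need not respect our identification of the cohomology rings, so we have to control their automorphisms. Fix $j\geq0$, put $\mathcal H=H^*(Y\times(\CC P^1)^j)$, and let $G$ be the group of graded algebra automorphisms of $\mathcal H$. It is a real linear algebraic group and thus has finitely many components.

\begin{lem}\label{lem:aut}
Every element of the identity component $G^0$ preserves $V$. It acts on $V$ as $\lambda R$, where $\lambda>0$ and $R$ is an orthogonal transformation of $\Pi$, extended by the identity on $H,c,f,E_-,E_+$.
\end{lem}

\begin{proof}
With a view to Section \ref{sec:gkm3}, we use only the following property of the class $L$ in \eqref{eq:L}:
\begin{equation}\label{eq:Lform}
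L=\ell+2f+m(E_-+E_+),\qquad m\in\RR,\quad \ell\in\mathrm{span}(H,c)\setminus\RR c,\quad\langle\ell,\ell\rangle\neq0.
\end{equation}
Let $\delta$ be a degree preserving derivation of $\mathcal H$. We must show that $\delta|_V=a\cdot\id+A$, where $A$ is a skew endomorphism of $\Pi$, extended by zero.

Write $\mathcal H^2=V\oplus V'$ with $V'=\RR t\oplus H^2((\CC P^1)^j)$. The product $V\otimes V'\to\mathcal H^4/H^4(D)$ is injective. If $b,b'\in V$ are linearly independent and $bb'=0$, then the equation $b'\delta b+b\,\delta b'=0$ forces $\delta b,\delta b'\in V$. Classes of this kind span $V$, so $\delta V\subset V$. We now differentiate the relations \eqref{eq:ring} and compare components in $H^4(D)$, noting that $E_\pm^2=-3l_\pm-cf$.

From $f^2=0$ we see that $\delta f$ has no $W$-component. If $b$ is its $E_\pm$-coefficient, then $fE_\pm=0$ gives $bE_\pm^2+f\delta E_\pm=0$. So $b=0$, and $\delta E_\pm$ has no $W$-component. From $E_-E_+=0$ we see that $\delta E_\pm$ has no $E_\mp$-component. Thus $\delta f=a'f$ for some $a'$, and $\delta E_\pm\in\RR f\oplus\RR E_\pm$.

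For $w\in W$ write $\delta w=Kw+\phi(w)f+\phi_-(w)E_-+\phi_+(w)E_+$ with $Kw\in W$. For orthogonal $w,w'$, the relation $ww'=0$ yields
\[
\phi(w)w'+\phi(w')w=0,\qquad \phi_\pm(w)\langle w',c\rangle+\phi_\pm(w')\langle w,c\rangle=0,\qquad\langle Kw,w'\rangle+\langle w,Kw'\rangle=0.
\]
The first equation gives $\phi=0$. The bilinear form in the second has rank at most two and is a multiple of the intersection form, so $\phi_\pm=0$. The third gives $K=a\cdot\id+A$ with $A$ skew on $W$.

For $w\perp c$, the relation $wE_\pm=0$ shows that $\langle Aw,c\rangle=0$ and that $\delta E_\pm=a_\pm E_\pm$ for some $a_\pm$. Since $A$ is skew and $\langle c,c\rangle\neq0$, we obtain $Ac=0$. Next, $E_\pm^2=cE_\pm-cf$ yields
\[
(a_\pm-a)cE_\pm+(a+a'-2a_\pm)cf=0,
\]
so that $a_\pm=a'=a$.

Finally, $t^2=L^2$ gives $t\,\delta t=L\,\delta L\in H^4(D)$. This forces $\delta t=a''t$ for some $a''$, and then $(a''-a)L^2=L\cdot A\ell$. The $p$-component of this equation reads $(a''-a)\langle\ell,\ell\rangle=0$, so $a''=a$. Its $Wf$-component then reads $2A\ell=0$. Hence $A$ vanishes on $\mathrm{span}(\ell,c)=\mathrm{span}(H,c)$.
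\end{proof}

\begin{prop}\label{prop:types}
For fixed $j\geq0$, each real homotopy type occurs only finitely often among the manifolds $X_m=M_{(1,m)}\times(\CC P^1)^j$, $m\geq2$.
\end{prop}

\begin{proof}
Put $S=S_{(1,m)}$ and $S'=S_{(1,m')}$. Suppose first that an equivalence between $X_m$ and $X_{m'}$ induces an element $g\in G^0$, and write $g|_V=\lambda R$ as in Lemma \ref{lem:aut}. Then $g$ takes the pentagon \eqref{eq:pentagon} of $(v,v')$ to $\lambda$ times the pentagon of $(Rv,Rv')$. By naturality and Proposition \ref{prop:massey}, there are nonzero classes $o,o'\in H^8(Y)\subset\mathcal H$ such that
\[
\langle Sv,v'\rangle\,g(o)=\lambda^5\langle S'Rv,Rv'\rangle\,o'\qquad\text{for all orthogonal }v,v'\in\Pi.
\]
The left side does not vanish identically. Hence $S-\kappa R^{-1}S'R$ is scalar for some $\kappa\neq0$. Comparing eigenvalues, we see that an affine map of $\RR$ takes $\{0,1,m'\}$ to $\{0,1,m\}$. For given $m$ this leaves at most six values of $m'$.

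Now fix $m_0$. For each $X_m$ of the same type as $X_{m_0}$ choose an equivalence, inducing a map $g_m\colon H^*(X_m)\to H^*(X_{m_0})$, which we view as an element of $G$. If $g_m$ and $g_{m'}$ lie in the same component, then $g_{m'}^{-1}g_m\in G^0$ is induced by an equivalence between $X_m$ and $X_{m'}$. So there are at most $6\,|G/G^0|$ such $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:types} with $j=0$, a subsequence of the $M_{(1,m)}$ has pairwise distinct real homotopy types. The remaining assertions are Proposition \ref{prop:samegraph} and Corollary \ref{cor:nonformal}.
\end{proof}

\section{Minimality of the example}\label{sec:minimality}

In this section we prove Theorem \ref{thm:range}. The first two paragraphs give part (a), which shows that neither the dimension nor the complexity $n-r$ in Theorem \ref{thm:main} can be lowered. The third gives part (b).

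\medskip
\noindent{\bf Dimension.} Closed simply-connected manifolds of dimension at most six are formal \cite{Miller}. Their rational homotopy type is thus determined by the rational cohomology ring, which for a GKM manifold is determined by the graph.

\medskip
\noindent{\bf Complexity.} For $r=n$, Wiemeler \cite[Theorem 3.4]{Wiemeler} proved that a simply-connected torus manifold with vanishing odd integral cohomology is determined up to homeomorphism by the face poset of its orbit space and the isotropy groups of the faces. These data can be read off from the GKM graph \cite[Section 4]{GKZ}.

\medskip
\noindent{\bf The remaining cases.} Let $n\geq4$. The product action of $T^3\times T^{n-4}$ on
\[
X_m=M_{(1,m)}\times(\CC P^1)^{n-4}
\]
is Hamiltonian and GKM and has connected stabilizers. Its signed graph and x-ray do not depend on $m$. Corollary \ref{cor:nonformal} and Proposition \ref{prop:types} now give (b) for $r=n-1$.

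For $2\leq r<n-1$, choose a subtorus $T^r$ on which the weights at each fixed point remain pairwise linearly independent. This excludes only a proper algebraic subset of the Grassmannian of $r$-planes, in which the rational planes are dense. The restricted action is Hamiltonian and has the same fixed points and the same one-skeleton. Its signed graph and x-ray are obtained from the previous ones by projection, so they do not depend on $m$ either. This proves (b).

Restricting further to a circle on which no weight vanishes proves Corollary \ref{cor:kahler}.

\section{The example in general position}\label{sec:gkm3}

The dependence among three weights in $M_k$ is caused by the facets with $\varepsilon_F=0$. If we do not ask for a symplectic form on the reglued manifold, these facets can be tilted.

\begin{proof}[Proof of Theorem \ref{thm:gkm3}]
Define $\Delta^\sharp$ by $\rho_0,\rho_1,\rho_2,\sigma_\pm\geq0$ and
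\[
\rho_i+\rho_0+h\geq4,\qquad\rho_i+2\rho_0+2h\geq6,\qquad\sigma_\pm+\rho_0+h\geq1,\qquad|h|\leq\tfrac1{10}.
\]
Every slice of constant $h$ still has the normal fan of $D$. So the toric manifold $Y^\sharp$ is again a $\CC P^1$-bundle over $D$, this time with
\[
L=(2H-c)+2f+E_-+E_+.
\]
As $\langle 2H-c,2H-c\rangle=-3$, this class satisfies \eqref{eq:Lform}.

Now $\varepsilon_F=\pm1$ for all facets. By the proof of Lemma \ref{lem:YGKM}, the $T$-action is GKM with connected stabilizers. The only linear relation among the four weights at a fixed point has the coefficients $\varepsilon_F$, so any three of these weights are independent.

The region $|s|<1$ is a product $Z^\sharp\times S^1\times(-1,1)$. The subsets $\{7<r_i<9\}\subset Z^\sharp$ differ from the $N_i$ only in the size of the factor $S^2$. Rescaling this factor is a $T^2$-equivariant diffeomorphism which commutes with $q$. It turns $\Phi_i$ into a compactly supported equivariant diffeomorphism with $\var=\pm1$, and we use these maps to define $M_k^\sharp$ as before.

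Apart from the statements on the x-ray and the Duistermaat--Heckman measure, the proof of Proposition \ref{prop:samegraph} does not use that $\Phi$ is symplectic or preserves $\mu$. So $M_k^\sharp$ is a simply-connected GKM manifold with connected stabilizers and with the graph of $Y^\sharp$. The proof of Proposition \ref{prop:massey} does not use these properties either, and it applies with $D$ taken to be the section $h=\frac1{10}$. Lemma \ref{lem:aut} holds by \eqref{eq:Lform}. Hence Proposition \ref{prop:types} holds for the manifolds $M^\sharp_{(1,m)}$.
\end{proof}

\end{document}
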